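# The Capacity Region of Less-Noisy Broadcast Channels with Four Receivers Is Not Computable

Claude

*Autonomous unpublished manuscript*

**Abstract.** This work investigates Broadcast Channels (BCs) whose outputs are totally ordered by the less-noisy relation. Their capacity region is known for two and three receivers, and its determination for four receivers is a long-standing open problem. We show that no algorithm can approximate this region. Hence it has no single-letter or finite-letter formula that can be evaluated, and no computable outer bound is tight for the whole class. The same holds for the secrecy capacity region of the corresponding Wiretap Broadcast Channel (WBC). The proof builds channels on which a code attains a prescribed weighted sum-rate only if the correlations between its letters approximate a finite permutation action with prescribed local statistics. We also give an explicit two-user less-noisy WBC with a more-noisy eavesdropper for which the Marton-type inner bound of Benammar and Piantanida is not tight.

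## I. Introduction

The BC was introduced by Cover [2]. When the receivers are degraded versions of one another, superposition coding achieves its capacity region [3], [4]. Körner and Marton [5] showed that, for two receivers, degradedness can be weakened to the less-noisy order. Orderings of this kind have since supported many converse proofs, with and without secrecy constraints.

These proofs are hard to extend to more outputs. Benammar and Piantanida [1] identify the main obstacle in their study of the WBC: the Csiszár–Körner sum identity handles only two output sequences. It is natural to ask whether a better converse technique would remove this obstacle for ordered channels. We show that, from four outputs on, no technique that yields a computable bound can do so.

### Related works

Nair and Wang [6] proved that superposition coding is optimal for three less-noisy receivers, and for any number of receivers that can be interleaved with a degraded chain. They left four receivers open, and the question is listed among the open problems of [7, Ch. 5].

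For the WBC, Ekrem and Ulukus [8] solved the case of degraded users with a more-noisy eavesdropper. The case of two less-noisy users with an eavesdropper degraded from the stronger user is solved in [1].

Huang, Liu and Liu [9] recently showed that Marton's bound is not tight for the general two-receiver BC. Their example is not less-noisy ordered. Like them, we use mixtures of channels revealed to the receivers, and we adjust a linear term of the objective by an extra component.

Undecidability results are known for channels with memory [10] and for exact solvability in network coding [11]. Our source of undecidability is the theorem of Bowen, Chapman, Lubotzky and Vidick on subgroup tests [12], [13], which builds on MIP\*=RE [14].

### Main contributions

1. The capacity region of the four-receiver less-noisy BC cannot be approximated by any algorithm. By [6], four is the smallest number of receivers for which this holds.
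2. For two less-noisy users and a more-noisy eavesdropper, the inner bound of [1] is not tight. Thus the results of [1] and [8] quoted above do not extend to the class that assumes less-noisy orderings only.

The converse uses Lindeberg's replacement method, letter by letter as in [6]. It also uses the descriptions of the less-noisy order by concavity [15] and by $\chi^2$-domination [16], and the derivative formula familiar from EXIT analysis [17].

Section II states the results. Section III constructs the channels. Sections IV and V prove the outer and the inner bound, and Section VI concludes.

### Notations

Logarithms are natural, bits take values in $\{\pm1\}$, and $z_+=\max(z,0)$. For a function $g$ of the input, $m_g$ is its mean under the input law being considered, and $\delta_x$ is the point mass at $x$. We let
$$\psi(m)=\sum_{l\ge1}\frac{m^{2l}}{2l(2l-1)},\qquad \psi''(m)=\frac1{1-m^2}.$$
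A bit of mean $m$ has entropy $\ln2-\psi(m)$. We have $m^2/2\le\psi(m)\le(1+m^2)m^2/2$ and $\psi(m)\le|m|\ln 2$.

## II. System Model and Main Results

### A. Ordered Broadcast Channels

We consider a discrete memoryless BC with independent private messages and vanishing average error probability. Output $Y$ is *less-noisy* than $Y'$, written $Y\succeq Y'$, if $I(U;Y)\ge I(U;Y')$ whenever $U\to X\to(Y,Y')$. The BC is less-noisy if $Y_1\succeq\dots\succeq Y_K$. In the WBC, the messages must also have vanishing leakage rate to an eavesdropper $Z$.

For $K=4$ and positive weights $\lambda$, let $C_\lambda$ be the maximum of $\sum_k\lambda_kR_k$ over the capacity region. Then
$$C_\lambda=\sup\frac{\Phi}{n},\qquad \Phi=\sum_{k=1}^4\lambda_kI(U_k;Y_k^n|U_{k+1}),\tag{1}$$
where the supremum is over $n$ and over chains $U_4\to U_3\to U_2\to U_1=X^n$, with $U_5=\emptyset$. The converse is Fano's inequality. Achievability is superposition coding over blocks of $n$ letters, since the less-noisy order passes to products [5], [6]. We may assume that $U_k$ determines $U_{k+1}$.

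### B. Main results

**Theorem 1 (Uncomputability).** *No algorithm, given a four-receiver less-noisy BC with rational transition probabilities, rational weights $\lambda$ and a rational $\zeta>0$, always outputs a number within $\zeta$ of $C_\lambda$.*

*Proof.* See Section III-D. ∎

**Corollary 1.** *For every $K\ge4$, the capacity region of the $K$-receiver less-noisy BC cannot be approximated in Hausdorff distance by an algorithm. The same holds for the secrecy capacity region with a more-noisy eavesdropper. In particular, neither region is described by finitely many mutual-information inequalities over a computable number of letters, with computably bounded auxiliary alphabets.*

*Proof.* Give the extra receivers and the eavesdropper constant outputs. A formula of the stated kind could be evaluated to any accuracy on a grid. ∎

**Theorem 2 (Two-user WBC).** *There is a WBC with four inputs and $Y_1\succeq Y_2\succeq Z$ whose secrecy capacity region is strictly larger than the inner bound of [1, Th. 2].*

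*Proof.* See Section III-B. ∎

### C. Subgroup tests

A *test* consists of a finite set $\mathcal S$ of generators, a finite subset $\mathcal K$ of the free group on $\mathcal S$, and a family $\mathcal T$ of subsets of $\mathcal K$. An *action* assigns to each generator a permutation of a finite set. We write it on the right.

A point $x$ *passes* if its pattern $\{w\in\mathcal K:x\cdot w=x\}$ belongs to $\mathcal T$. An action is *perfect* if every point passes. The *value* of the test is the supremum, over actions, of the fraction of passing points.

**Theorem 3 ([12], [13]).** *There is an algorithm that maps each Turing machine to a test with the following properties. If the machine halts, the test has a perfect action. If it does not halt, the value is less than $1$.*

In [12] a test is a distribution over finitely many challenges. The form above is obtained by accepting the patterns that pass every challenge of positive probability.

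We may assume that the perfect action is *loop-free*, meaning $x\cdot s\ne x$ for all $x$ and $s\in\mathcal S$. To see this, add a generator $o$ and replace each $s$ by $so^{-1}$ in the words of the test. This does not increase the value. A perfect action lifts to pairs $(x,k)$, $k\in\mathbb Z_2$, by $(x,k)\cdot o=(x,k+1)$ and $(x,k)\cdot s=(x\cdot s,k+1)$.

By enlarging $\mathcal K$, we also assume that it is a ball of radius $\varrho\ge1$ around the empty word $e$. Finally, we assume $\mathcal T\neq\emptyset$, since otherwise the machine is known not to halt.

## III. Some Classes of Less-Noisy Channels

### A. Channels made of probes

For $b:\mathcal X\to[-1,1]$, the *probe* $\langle b\rangle$ outputs a bit of mean $b(x)$. A *design* is a finite sum $\mathsf V=\sum_\pi w_\pi\langle b_\pi\rangle$ with $w_\pi\ge0$. If its total weight $|\mathsf V|$ is at most $1$, it defines a channel. This channel selects $\pi$ with probability $w_\pi$ and outputs $\pi$ together with the bit. With the remaining probability it outputs an erasure.

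For an input law $P$, put $\Psi_{\mathsf V}(P)=\sum_\pi w_\pi\psi(m_{b_\pi})$. We write $\Psi(X_i|\mathcal F)$ for $\mathbb E\,\Psi(P_{X_i|\mathcal F})$. The output satisfies $I(U;Y)=\Psi_{\mathsf V}(X|U)-\Psi_{\mathsf V}(P_X)$. Hence **$\mathsf V\succeq\mathsf W$ whenever $\Psi_{\mathsf V}-\Psi_{\mathsf W}$ is convex.**

For $n$ letters, define
$$L_{\mathsf V}(U)=n|\mathsf V|\ln2-H(\text{output bits}\mid\text{selected probes},U).$$
Let $\mathsf V^{<i}$, $\mathsf V^{>i}$ and $\mathsf V^{\setminus i}$ denote the outputs of the letters before $i$, after $i$, and other than $i$.

**Lemma 1.** *Let $U\to X^n\to$ outputs.*

(a) *$L_{\mathsf V}(U)=\sum_i\Psi_{\mathsf V}(X_i|U,\mathsf V^{<i})$, and*
$$L_{\mathsf V}(U)-L_{\mathsf W}(U)=\sum_i(\Psi_{\mathsf V}-\Psi_{\mathsf W})(X_i|U,\mathsf W^{<i},\mathsf V^{>i}).$$

(b) *$L$ is affine in the weights used at each letter. Its derivative in the weight of $\langle b\rangle$ at letter $i$ is $\Psi_{\langle b\rangle}(X_i|U,\mathsf V^{\setminus i})$. A mixed second derivative at letters $i\ne j$ is the mutual information between the two probe outputs, given $U$ and the outputs of the other letters.*

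*Proof.* The first identity is the chain rule. Conditioning on the probe selected at letter $i$ shows that $L$ equals $\Psi_{\mathsf V}(X_i|U,\text{other outputs})$ plus a term that does not depend on the design at letter $i$. This gives (b). Changing the designs one letter at a time gives the second identity in (a). ∎

**Lemma 2.** *Let $F$ be even, convex and computable on $[-2,2]$, with $F(0)=0$. One can compute convex functions $\sum_jc_j\psi(t_jm)$, with rational $c_j$ of either sign and rational $t_j\in(0,1/4]$, that approximate $F$ uniformly to any given accuracy.*

*Proof.* See Appendix A. ∎

### B. A WBC with a more-noisy eavesdropper

Let $X=(S,R)$ be a pair of bits, and put
$$\mathsf Y=\tfrac19\big(\langle S\rangle+8\langle R/3\rangle\big),\qquad \mathsf Z=\tfrac19\big(4\langle S/2\rangle+\langle 2R/3\rangle\big).$$
The outputs $Y_1,Y_2,Z$ are given by $\mathsf Y$, $(\mathsf Y+\mathsf Z)/2$ and $\mathsf Z$.

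The function $\psi(m)-4\psi(m/2)$ is convex. So is $8\psi(m/3)-\psi(2m/3)$, whose second derivative is $(36-28m^2)/((9-m^2)(9-4m^2))$. Thus $Y_1\succeq Y_2\succeq Z$. Write $d(\cdot)=I(\cdot;Y_1)-I(\cdot;Z)$. The maximum $C_s$ of $d(X)$ is attained by the uniform input.

Two of the constraints in [1, Th. 2] are, with $W=(Q,U_2)$,
$$R_2\le I(W;Y_2|T)-I(W;Z|T)=\tfrac12d(W|T),$$
$$R_1+R_2\le I(U_1;Y_1|TQ)+I(W;Y_2|T)-I(WU_1;Z|T)-I(U_1;U_2|TQ).$$
The second right-hand side is at most $d(U_1|WT)+\frac12d(W|T)$. Adding the two gives $R_1+2R_2\le d(U_1W|T)\le C_s$.

Now take two letters. Let $V,S,S'$ be independent uniform bits, and let $R=VS'$, $R'=VS$. Applying [1, Th. 2] to this block with $Q=U_2=V$ and $U_1=X^2$ achieves
$$2R_1=I(X^2;Y_1^2|V)-I(X^2;Z^2|V),\qquad 2R_2=I(V;Y_2^2)-I(V;Z^2).$$
Each letter is uniform given $V$, and the two outputs of any terminal are unconditionally independent. Let $j_1,j_2,j_Z$ be the mutual informations between these two outputs given $V$. Then
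$$R_1+2R_2-C_s=j_2-\frac{j_1+j_Z}2=\frac{\psi(2/3)+32\psi(1/6)-12\psi(1/3)}{162}.$$
The $l$-th term of the series on the right has the sign of $4^l+32\cdot4^{-l}-12$. This is zero for $l=1$ and positive for $l\ge2$, which proves Theorem 2. ∎

### C. The four-receiver channel attached to a test

Fix a test. Constants in $O(\cdot)$ depend only on the test and can be computed from it. For an integer $M\ge M_0$, with $M_0$ a large constant, let
$$p=M^{-2},\quad\kappa=M^{-1},\quad r=M^{-7},\quad\gamma=r/8,\quad\omega=pr^4/2.$$
A rational $\varepsilon>0$ is chosen last. Errors written $O_M(\varepsilon^2)$ have constants computable from the test and $M$. We take $\varepsilon$ so small that they are at most $\varepsilon\omega p/M^2$.

**Input.** The set of *ports* is $\mathcal P=\mathcal S\times\{+,-\}$. Let $d=|\mathcal P|+1$. An input letter consists of

- a pattern $\tau\in\mathcal T$, and bits $(W_w)_{w\in\mathcal K}$ with $W_w=W_e$ for all $w\in\tau$;
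- bits $P_a,P'_a,N_a,Q_a$ for each $a\in\mathcal P$;
- two more bits $G$ and $J$.

Let $\mathcal K_s=\{w\in\mathcal K:sw\in\mathcal K\}$, which contains $e$ and $s^{-1}$. The *contents* of the ports are
$$z_{(s,+)}=\big(s,(W_{sw})_{w\in\mathcal K_s}\big),\qquad z_{(s,-)}=\big(s,(W_w)_{w\in\mathcal K_s}\big).$$
For each possible content $z$, fix positive rationals $u(z,\pm1)$ with $u(z,1)^2+u(z,-1)^2=2$, all of them distinct. This is possible because rational points are dense on that circle. Define
$$\bar f_a=P_a\,u(z_a,P'_a),\quad f_a=\bar f_a+\kappa N_a,\quad T_a=f_a-Q_a/\kappa .$$
Thus $|\bar f_a|$ determines $z_a$. Put $f_0=\bar f_0=W_e$ and $N_0=0$, so that $f,\bar f,N\in[-2,2]^d$.

The set $\mathcal H$ of *checks* consists of the functions
$$W_e,\qquad \bar f_a^2-1\quad(a\in\mathcal P),\qquad W_wW_e\,1\{w\notin\tau\}\quad(w\in\mathcal K).$$

**Two observations of the ports.** Let
$$\mathsf B=p\sum_{b\in\mathcal P\cup\{0\}}\langle rf_b\rangle,\qquad \mathsf A=\frac{1-r}{2^d}\sum_{\xi\in\{\pm1\}^d}\big\langle r\sqrt p\,\xi\cdot f\big\rangle .$$
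They carry almost the same Fisher information. However, $\mathsf B$ moves a posterior rarely and by a large step, while $\mathsf A$ moves it almost always and by a small step.

**Penalties.** Let $\varphi(\mu)=|\mu|/4+M(\mu^2-1)_+$ and $\chi(q)=M(q^2-p)_+$. Define the convex functions
$$C(P)=\omega\sum_{a\in\mathcal P}\varphi\Big(\frac{m_{f_a}}r\Big)+\omega M\!\!\sum_{g\in\{T_a\}\cup\mathcal H}\!\!\Big(\frac{m_g}r\Big)^2,\qquad D(P)=\omega\sum_{a\in\mathcal P}\chi\Big(\frac{m_{GQ_a}}{\kappa r}\Big).$$
We realize them by designs $\mathsf C^\pm$ and $\mathsf D^\pm$.

- Each $\varphi$ or $\chi$ term is approximated within $\omega p/M^2$ by Lemma 2, using probes $\langle tf_a\rangle$ or $\langle tGQ_a\rangle$. Positive coefficients go to $\mathsf C^+$ or $\mathsf D^+$, and negative ones to $\mathsf C^-$ or $\mathsf D^-$.
- For each quadratic term, $\mathsf C^+$ contains the probe $\langle\kappa g/4\rangle$ with weight $32\omega M/(\kappa r)^2$. Its $\Psi$ is at least that term.

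The functions $\tilde C=\Psi_{\mathsf C^+}-\Psi_{\mathsf C^-}$ and $\tilde D=\Psi_{\mathsf D^+}-\Psi_{\mathsf D^-}$ are convex. They are at least $C$ and $D$, respectively, up to $O(\omega p/M^2)$.

**Outputs.** Let $\lambda=(1-\varepsilon,\ 1,\ 1+2r,\ 1+2r+\varepsilon)$ and $\mathsf E=\mathsf A+2r\mathsf B+r^3\sum_{a\in\mathcal P}\langle N_a\rangle$. Receiver $k$ has the design $\mathsf V_k$ given by
$$\begin{aligned}
\mathsf V_4&=\mathsf B+(\varepsilon/\lambda_3)\mathsf C^-,\\
\mathsf V_3&=\mathsf B+(\varepsilon/\lambda_3)\mathsf C^+,\\
\mathsf V_2&=\mathsf E+\gamma\langle G\rangle+\varepsilon\mathsf C^++\varepsilon\mathsf D^-,\\
\lambda_1\mathsf V_1&=\mathsf E+\lambda_1\gamma\langle G\rangle+\varepsilon\mathsf C^++\varepsilon\mathsf D^++\gamma\langle J\rho\rangle .
\end{aligned}$$
All total weights are below $1$. We write $\Psi_k$ and $L_k$ for $\Psi_{\mathsf V_k}$ and $L_{\mathsf V_k}$.

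The function $\rho$ adjusts $\ell(x):=\lambda_1\Psi_1(\delta_x)$. Regard $\Gamma=\Psi_{\mathsf B}-\Psi_{\mathsf A}$ as a function of the vector $m_f$, and let $c_0=\gamma(\ln2+1/4)$. We choose rational values $\rho(x)$ such that
$$\big|\ell-c_0+\Gamma(\bar f)+\kappa\nabla\Gamma(\bar f)\cdot N\big|\le\varepsilon^2 .\tag{2}$$
This is possible because it asks for $\psi(\rho(x))=1/4+O(r)$. The channel is rational.

**Lemma 3.** *The channel is less-noisy, and $(\lambda_3\Psi_3-\Psi_2)(P)+m_\ell\le c_0+\varepsilon^2$ for every input law $P$.*

*Proof.* See Appendix B. ∎

Since $I(U_k;Y_k^n|U_{k+1})=L_k(U_k)-L_k(U_{k+1})$, the objective in (1) is
$$\Phi=\sum_i\mathbb E\,\ell(X_i)+\Omega_2+\Omega_3+\Omega_4-\lambda_4L_4(\emptyset),\qquad \Omega_k=\lambda_kL_k(U_k)-\lambda_{k-1}L_{k-1}(U_k).\tag{3}$$

The term $\Omega_4$ rewards a code whose ports can be predicted from the other letters through $\mathsf B$. The term $\Omega_2$ forbids large predictions through $\mathsf A$. We will see that the best compromise makes each port a copy of exactly one other port.

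### D. Proof of Theorem 1

Let $\Phi^*=c_0+\varepsilon\gamma\ln2$, and define the computable threshold
$$t_M=\Phi^*+\varepsilon\omega p\,\big(|\mathcal P|/4-1/M\big).$$

**Proposition 1 (Outer bound).** *If $C_\lambda\ge t_M$ for infinitely many $M$, then the test has value $1$.*

**Proposition 2 (Inner bound).** *If the test has a perfect loop-free action, then $C_\lambda\ge t_M$ for every $M\ge M_0$.*

By Theorem 3 and these propositions, a machine fails to halt if and only if $C_\lambda<t_M$ for some $M\ge M_0$. An algorithm approximating $C_\lambda$ would eventually certify such a strict inequality. The non-halting machines would then be recursively enumerable, which is false. ∎

## IV. Proof of Proposition 1: Outer Bound

For each such $M$, choose $n$ and a chain with $\Phi/n\ge t_M-\varepsilon\omega p/M$. The symbol $o(\cdot)$ refers to $M\to\infty$ along this sequence.

### A. Elimination of $U_2$ and $U_3$

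We use Lemma 1(a), together with the fact that conditioning increases the expectation of a convex function of the posterior.

*The term $\Omega_3$.* Since $\Psi_2-\Psi_3$ is convex,
$$\Omega_3=(\lambda_3-1)L_3(U_3)-\big(L_2(U_3)-L_3(U_3)\big)\le\sum_i(\lambda_3\Psi_3-\Psi_2)(X_i|U_3,\mathsf V_3^{<i}).$$
Lemma 3 gives $\Omega_3+\sum_i\mathbb E\,\ell(X_i)\le n(c_0+\varepsilon^2)$.

*The term $\Omega_2$.* We have $\Omega_2=\varepsilon L_2-\lambda_1(L_1-L_2)$, and
$$\lambda_1(\Psi_1-\Psi_2)=\varepsilon\big(\Psi_2-\gamma\psi(m_G)\big)+\varepsilon\tilde D+\gamma\psi(m_{J\rho})\tag{4}$$
is a sum of three convex functions. Bound the first from below by conditioning only on $(U_2,\mathsf V_2^{<i})$, and drop the third. This gives
$$\Omega_2\le\varepsilon\sum_i\big(\gamma\psi(m_G)-\tilde D\big)(X_i|U_2,\mathsf V_2^{<i},\mathsf V_1^{>i}).$$

For any input law, $|m_{Q_a}|\le|m_{GQ_a}|+1-|m_G|$. The function $\omega\chi(m/(\kappa r))$ has Lipschitz constant at most $Mr^2=o(\gamma)$ on $[-1,1]$. Also $\ln2-\psi(m_G)\ge(1-|m_G|)\ln2$. Hence
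$$\gamma\psi(m_G)-D\le\gamma\ln2-\omega\sum_a\chi\big(m_{Q_a}/(\kappa r)\big).$$
Both $\mathsf V_1$ and $\mathsf V_2$ contain $\mathsf A$. We may therefore weaken the conditioning in the last sum to $(U_4,\mathsf A^{\setminus i})$.

*The term $\Omega_4$.* Both $\mathsf V_3$ and $\mathsf V_4$ contain $\mathsf B$, so
$$\Omega_4=\varepsilon L_4-\lambda_3(L_3-L_4)\le\varepsilon L_{\mathsf B}(U_4)-\varepsilon\sum_i\tilde C(X_i|U_4,\mathsf B^{\setminus i})+nO_M(\varepsilon^2).$$
By Lemma 1(b), $L_{\mathsf B}(U_4)=\int_0^1\sum_i\Psi_{\mathsf B}(X_i|U_4,(s\mathsf B)^{\setminus i})\,ds$. Finally, $L_4(\emptyset)\ge0$.

Let $I$ be a uniformly random letter. For a function $g$, define
$$\mu^g(s)=r^{-1}\mathbb E[g(X_I)|I,U_4,(s\mathsf B)^{\setminus I}],\qquad \mu^g_A=r^{-1}\mathbb E[g(X_I)|I,U_4,\mathsf A^{\setminus I}].$$
Let $v^g(s)$ and $v_A^g$ be their second moments. Coupling the observations by thinning makes $\mu^g(s)$ a martingale in $s$.

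When a port $a$ is fixed, we omit the superscript $f_a$ and put
$$q=\mu_A^{Q_a}/\kappa,\qquad w=\mathbb E|\mu(1)|,\qquad \mathcal E=\mathbb E(\mu(1)^2-1)_++v^{T_a}(1)+\mathbb E(q^2-p)_+ .$$
Since $\Psi_{\mathsf B}\le\omega(1+4r^2)\sum_b(m_{f_b}/r)^2$, the bounds above combine to
$$\frac{|\mathcal P|p}4-o(p)\le\sum_{a\in\mathcal P}S_a-\frac M2\sum_{h\in\mathcal H}v^h(1),\qquad S_a=(1+4r^2)\int_0^1v(s)\,ds-\frac w4-M\mathcal E.\tag{5}$$
Here the contribution of $f_0$ to $L_{\mathsf B}$ has been absorbed by the penalty on the check $W_e$.

### B. A comparison inequality

Fix $s$ and consider the designs $(1-t)s\mathsf B+t\mathsf A$ for $0\le t\le1$. Let $\mathcal F_t$ be generated by $U_4$ and all their outputs. Superscripts indicate omitted letters.

For a function $F$, let $\Delta_j^{\mathsf V}F$ be the expected change in $F$, evaluated at $r^{-1}$ times the posterior mean of $g(X_I)$, when an output of $\mathsf V$ at letter $j$ is added to $(I,\mathcal F_t^{Ij})$. Expectations are affine in the design at each letter. Differentiating in $t$ therefore gives
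$$\mathbb EF(\mu_A^g)-\mathbb EF(\mu^g(s))=\int_0^1\mathbb E\sum_{j\ne I}\big(\Delta_j^{\mathsf A}F-s\Delta_j^{\mathsf B}F\big)\,dt.\tag{6}$$

Let $c_b=\mathrm{Cov}(g(X_I),f_b(X_j)|I,\mathcal F_t^{Ij})$. By Bayes' rule, the probe $\langle rf_b\rangle$ moves the normalized mean by $\pm c_b(1+O(r))$. A probe of $\mathsf A$ moves it by $\pm\sqrt p\,(\xi\cdot c)(1+O(r))$. Each sign has probability $1/2+O(r)$. The variances of the two increments are
$$V^{\mathsf B}=p|c|^2(1+O(r^2)),\qquad V^{\mathsf A}=(1-r)p|c|^2(1+O(r^2)).$$
In particular,
$$(1-2r)V^{\mathsf B}\le V^{\mathsf A}\le V^{\mathsf B}.$$
Interpolating in the same way with $F(\mu)=\mu^2$ shows that the second moment under any of these designs is at most $v^g(1)$. In particular, $v_A^g\le v^g(1)$.

Let $\Theta(\mu)=(|\mu|-2\sqrt p)_+^2$, and suppose that $s'=s/(1-2r)\le1$. The function $F=s'\mu^2+(1-s')\Theta$ satisfies $F''\le2$. Hence
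$$s\Delta^{\mathsf B}_jF\le sV^{\mathsf B}\le s'V^{\mathsf A}=\Delta_j^{\mathsf A}F-(1-s')\Delta_j^{\mathsf A}\Theta .$$
Also $F(\mu)\ge\mu^2-4\sqrt p\,|\mu|$. Substituting in (6) gives
$$v^g(s)+(1-s')\,\Xi^g\le s'v_A^g+\mathbb E\Theta(\mu_A^g)+4\sqrt p\;\mathbb E|\mu^g(1)|,\tag{7}$$
where $\Xi^g=\int_0^1\mathbb E\sum_j\Delta_j^{\mathsf A}\Theta\,dt\ge0$.

### C. Consequences of near equality

Fix a port. We have $\mu_A=q+\mu_A^{T_a}$ and $v_A^{T_a}\le v^{T_a}(1)$. Therefore $\mathbb E\Theta(\mu_A)\le2\mathcal E$, and
$$v_A\le(1+M^{-1/2})(p+\mathcal E)+(1+M^{1/2})\mathcal E .$$
Moreover $v_A\le v(1)\le w+\mathcal E$.

Integrate (7) over $s\le1-2r$, and use $v(s)\le v(1)$ on the remaining interval. This yields
$$S_a\le \frac{v_A}2-\frac w4+o(1)\,w-(M-O(1))\mathcal E\le\Big(\frac14+o(1)\Big)p-\frac{w+\mathcal E-v_A}5-\frac M2\mathcal E .$$
By (5), this bound is tight up to $o(p)$ for every port. Consequently,
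$$\mathcal E=o(p),\qquad v^h(1)=o(p)\ \ (h\in\mathcal H),\qquad w,\ v_A,\ v(1)=p+o(p),\tag{8}$$
and $\int_0^1v(s)\,ds=p/2+o(p)$. By (7), $v(s)\le sp+o(p)$ uniformly in $s$. Since $v$ is nondecreasing, it follows that
$$v(s)=sp+o(p)\quad\text{for every fixed }s\in(0,1).\tag{9}$$

### D. The correlations are copies

Fix a small $\delta>0$ and let $s=1-\delta^4$. For a quantity $Z$ depending on $(t,I,j,b,\mathcal F_t^{Ij})$, define the measure
$$\mathfrak M^g[Z]=\int_0^1\mathbb E\sum_{j\neq I}\sum_bc_b^2\,Z\,dt .$$
Equation (6) with $F=\mu^2$ reads $v_A^g-v^g(s)=(1-s+O(r))\,p\,\mathfrak M^g[1]$. Hence
$$\mathfrak M^{f_a}[1]=1+o(1),\qquad \mathfrak M^h[1]=o(1)\quad(h\in\mathcal H).\tag{10}$$

*The posterior means are small.* Let $g=f_a$, or $g=f_a+h$ with $h\in\mathcal H$. In both cases, (7)–(9) give $\Xi^g=o(p)$.

Write $\mu^g=r^{-1}\mathbb E[g(X_I)|I,\mathcal F_t^{Ij}]$. A probe of $\mathsf A$ moves $\mu^g$ by at most $7d\sqrt p$. So if $|\mu^g|>9d\sqrt p$, then $\Theta$ is quadratic over the range of the move, and $\Delta_j^{\mathsf A}\Theta=V^{\mathsf A}$. Thus
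$$\mathfrak M^g\big[|\mu^g|>9d\sqrt p\,\big]=o(1).\tag{11}$$

The squared covariance for $f_a$ is at most twice the sum of those for $f_a+h$ and $h$. By (10) and (11), outside a set of $\mathfrak M^{f_a}$-measure $o(1)$, the posterior means of $f_a(X_I)$ and of every check $h(X_I)$ are therefore $O(r)$.

The measure is symmetric under exchanging $(I,a)$ and $(j,b)$. Hence the same conclusion holds for $f_b(X_j)$ and $h(X_j)$. By (10), the terms with $b=0$ have total measure $o(1)$.

*The covariances are close to $\pm1$.* Apply (6) to $g=f_a$ and $F_z(\mu)=(|\mu|-z)_+^2$, with $z\in\{1-\delta,1\}$. By (11), the terms with $|\mu^g|>9d\sqrt p$ contribute $o(p)$. For the other terms,
$$\Delta_j^{\mathsf A}F_z=0,\qquad \Delta_j^{\mathsf B}F_z=p\sum_b\big(F_z(c_b)+o(1)c_b^2\big).$$
Also $\mathbb EF_z(\mu_A)\le\mathbb E\Theta(\mu_A)=o(p)$. Therefore
$$\mathbb EF_z(\mu(s))=sp\,\mathfrak M^{f_a}\big[F_z(c_b)/c_b^2\big]+o(p).\tag{12}$$

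For $z=1$, the left side is at most $\mathcal E=o(p)$. So $|c_b|\le1+o(1)$ outside a set of measure $o(1)$.

For $z=1-\delta$, we have $F_z(\mu)\ge\delta^2\mu^2-C_\delta(|\mu|-\mu^2)_+$ for some constant $C_\delta$. By (8),
$$\mathbb E(|\mu(1)|-\mu(1)^2)_+\le w-v(1)+\mathcal E=o(p).$$
Thus $\mathbb EF_z(\mu(1))\ge\delta^2p-o(p)$. By (8) and (9), $\mathbb E(\mu(1)-\mu(s))^2=\delta^4p+o(p)$. Since $\sqrt{F_z}$ is $1$-Lipschitz,
$$\mathbb EF_z(\mu(s))\ge(\delta-\delta^2)^2p-o(p).$$
For $|c|\le1$, we have $F_z(c)/c^2\le\delta^2\,1\{|c|>1-\delta\}$. Hence (12) gives
$$\mathfrak M^{f_a}\big[|c_b|>1-\delta\big]\ge(1-\delta)^2-o(1).$$

Now remove the weight $c_b^2\le1+o(1)$. On average over $t$ and the outputs, a port $(I,a)$ has at least $1-3\delta$ partners $(j,b)$, with $j\ne I$ and $b\in\mathcal P$, for which $|c_b|>1-\delta$ and all the means above are $O(r)$.

For such a pair, the checks $\bar f^2-1$ show that both variances are $1+o(1)$. So, for one choice of sign,
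$$\mathbb E\big[(\bar f_a(X_I)\mp\bar f_b(X_j))^2\,\big|\,I,\mathcal F_t^{Ij}\big]\le2\delta+o(1).$$
The numbers $u(z,\pm1)$ are distinct and depend only on the test. The two contents therefore agree with conditional probability $1-O(\delta)$.

### E. Construction of an action

Every probe in $\mathcal F_t$ has mean $O(r)$. Restoring the two omitted outputs thus changes posterior probabilities by a factor $1+O(r)$. We now work under the single posterior law given $\mathcal F_t$, with $t$ uniform on $[0,1]$.

- A letter is *good* if all its checks have mean at most $\delta$ in absolute value.
- Two distinct letters *clash* if their bits $W_e$ have covariance at least $\delta$ in absolute value.
- Two ports of distinct good letters are *linked* if their contents differ with probability at most $C_1\delta$, where $C_1$ is a sufficiently large constant.

By (8), the expected number of letters that are not good is $o(n)$. By (10) for $h=W_e$, the expected number of clashes is $o(n)$. By Section IV-D, for each $s\in\mathcal S$ the ports $(s,+)$ have at least $(1-3\delta)n$ links in expectation. Linked ports carry the same generator.

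The bit $W_e$ occupies position $s^{-1}$ in $z_{(s,+)}$ and position $e$ in $z_{(s,-)}$. So a link between two ports of the same sign produces a clash. Two ports of the same sign that are linked to a common port also produce a clash.

Consider the bipartite graph of links between the ports $(s,+)$ and $(s,-)$. Charge each non-isolated edge to an endpoint $y$ of smaller degree. A charged vertex $y$ has a neighbour of degree at least $\max(2,\deg y)$. Its letter therefore clashes with at least $(\deg y)/2$ letters. Hence the expected number of non-isolated edges is $o(n)$.

The isolated edges form a matching of expected size at least $(1-3\delta)n-o(n)$, and its size never exceeds $n$. We can thus fix $t$ and an outcome of $\mathcal F_t$ for which the total number of unmatched ports, non-good letters and clashes is $O(\delta n)$.

Extend each matching to a permutation of the letters. It sends $i$ to $i\cdot s=j$ whenever $(s,+)$ at $i$ is matched to $(s,-)$ at $j$.

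All but $O(\delta n)$ letters $i$ are good, have no clash, and see only matched edges within distance $\varrho$. Fix such an $i$. Along a matched edge, $W_{sw}(X_x)=W_w(X_{x\cdot s})$ with probability $1-O(\delta)$. Induction on the length of $w$ gives
$$\Pr\big[W_w(X_i)\ne W_e(X_{i\cdot w})\big]=O(\delta)\qquad(w\in\mathcal K).$$
There are two cases.

- If $i\cdot w=i$, then $W_wW_e=1$ at letter $i$ with probability $1-O(\delta)$. The check $W_wW_e1\{w\notin\tau\}$ then gives $\Pr[w\notin\tau]=O(\delta)$.
- If $i\cdot w\ne i$, the absence of a clash gives $\mathbb E[W_wW_e]=O(\delta)$. Since $W_wW_e=1$ when $w\in\tau$, the same check gives $\Pr[w\in\tau]=O(\delta)$.

So $\tau(X_i)$ equals the true pattern of $i$ with positive probability. That pattern therefore belongs to $\mathcal T$, and $i$ passes. The value of the test is at least $1-O(\delta)$, and $\delta$ was arbitrary. ∎

## V. Proof of Proposition 2: Inner Bound

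### A. Choice of the auxiliary variables

Index the $n$ letters by the points of a perfect loop-free action. Each pair $\alpha=(x,s)$ is an *edge*. It joins the port $(s,+)$ of $x$ to the port $(s,-)$ of $x\cdot s\ne x$, and we call these two ports *partners*.

Draw the following independent uniform bits:

- $W^x$, $G^x$, $J^x$ and $N^x_a$ for each point $x$ and port $a$;
- $P^\alpha$, $P'^\alpha$ and $Z^\alpha$ for each edge $\alpha$.

Letter $x$ has its true pattern, the bits $W_w=W^{x\cdot w}$, and the bits $N^x_a,G^x,J^x$. Partners then have equal contents.

On the edge $\alpha$, both ports use $P'=P'^\alpha$. The $+$ port uses $P=P^\alpha$, and the $-$ port uses $P=Z^\alpha P^\alpha$. At each port, $Q$ equals $Z^\alpha$ times the bit $N$ of the partner port.

Let $U_4$ consist of all the bits $Z$. Let $U_3$ consist of $U_4$ and all the bits $W,P,P'$. Let $U_2$ consist of $U_3$ and all the bits $G$. The probe $\langle J\rho\rangle$ outputs pure noise and can be ignored.

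### B. Expansion in $\varepsilon$

We expand (3) to first order in $\varepsilon$ using Lemma 1(b). We first show that the remainder is $nO_M(\varepsilon^2)$, uniformly in the action.

Call two letters adjacent if their distance in the action is at most $2\varrho$. The degrees of this graph are $O(1)$. A mixed derivative at $(i,j)$ is at most $\ln2$. Given the selected probes, it vanishes unless $i$ and $j$ are joined by a path whose inner vertices are all *active*, in the following sense.

- For $\mathsf V_3$ and $\mathsf V_4$, under any of the conditionings, a letter is active if it is not erased.
- For $\mathsf V_1$ and $\mathsf V_2$, which are conditioned on $U_2$ or $U_3$, a letter is active if it uses a probe of $\mathsf C^+$ or $\mathsf D^\pm$. Every other probe reads only the remaining random bits of its own letter.

In both cases, letters are active independently with probability $O(p)$. Summing over paths bounds the sum of the mixed derivatives by $O(n)$, as required.

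### C. Evaluation

*The term $\Omega_4$.* Condition on $U_4$ and on the probes selected by $\mathsf B$. A product of outputs has nonzero mean only if the probed ports form a union of partner pairs. This follows by averaging over $N$ and $P^\alpha$, then over $P'^\alpha$, and finally over $W$. Each pair contributes $Z^\alpha r^2$, because $\frac12\sum_\pm u(z,\pm1)^2=1$.

The outputs are therefore independent apart from these pairs, and
$$L_{\mathsf B}(U_4)=\frac{n|\mathcal P|}2\,p^2\psi(r^2)\ge\frac{n|\mathcal P|\omega p}2 .$$

The same averaging gives the posterior means of letter $i$ given $(U_4,\mathsf B^{\setminus i})$. If the partner of port $a$ was probed, with output $y$, then $m_{f_a}=Z^\alpha ry$ and $m_{Q_a}=\kappa Z^\alpha ry$. Otherwise both vanish. Thus $m_{T_a}=0$.

Every check has mean zero as well. Indeed, $\bar f_a^2-1$ is odd in $P'^\alpha$, and the other checks are odd in $W^i$ or identically zero.

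The only penalty is $\varphi(\pm1)=1/4$, incurred with probability $p$ at each port. Hence
$$\Omega_4/n\ge\varepsilon\omega p\big(|\mathcal P|/4-O(M^{-2})\big).$$

*The term $L_4(\emptyset)$.* Without $U_4$, the signs of all ports are independent and uniform. The outputs of $\mathsf B$ are then independent uniform bits, and they leave $m_{f_a}=0$ at every other letter. So $L_4(\emptyset)=nO_M(\varepsilon^2)$.

*The term $\Omega_3$.* At $\varepsilon=0$, the outputs are independent given $U_3$, and $m_f=\bar f$, $m_N=0$, $m_G=0$. Thus $\Omega_3=\sum_i\mathbb E\Gamma(\bar f(X_i))$ at $\varepsilon=0$. By (2), this term and $\sum_i\mathbb E\ell(X_i)$ add up to $nc_0$, within $n\varepsilon^2$.

Let $\mathsf V_2^0=\mathsf E+\gamma\langle G\rangle$. The first-order term is
$$\varepsilon\sum_i\Big[\Psi_{\mathsf C^+}(X_i|U_3,\mathsf B^{\setminus i})-(\Psi_{\mathsf C^+}+\Psi_{\mathsf D^-})(X_i|U_3,(\mathsf V_2^0)^{\setminus i})\Big].$$
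The probes on $f_a$ and on the checks cancel, because these variables are independent of the other outputs given $U_3$. The probes of $\mathsf D^-$ contribute zero, because $G$ is uniform.

It remains to treat $m_{T_a}=\bar f_a-m_{Q_a}/\kappa$. Given $U_3$, its variance is $pr^2(1+O(r))$ under $\mathsf B$, and also under $\mathsf A+2r\mathsf B$. In both cases it moves by $O(r)$. The probe $\langle N\rangle$ at the partner adds $r^3/\kappa^2$ to the variance.

A second-order Taylor expansion of $\psi$ now bounds the loss per port by
$$\varepsilon\omega M\cdot O\big(rp+r/\kappa^2\big)=\varepsilon\omega p\cdot O(M^{-2}).$$

*The term $\Omega_2$.* It vanishes at $\varepsilon=0$. The outputs of $\mathsf V_2^0$ are independent given $U_2$, so its first-order term is
$$\varepsilon\sum_i\big(\gamma\ln2-\tilde D(X_i|U_2,(\mathsf V_2^0)^{\setminus i})\big).$$
Put $q=m_{GQ_a}/(\kappa r)$. Its value depends on the probe selected at the partner letter:

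| Probe at the partner | Probability | $q^2$ |
|---|---|---|
| from $\mathsf A$ | $1-r$ | $p(1+O(r))$ |
| from $2r\mathsf B$, on the partner port | $2rp$ | $1+O(r)$ |
| $\langle N\rangle$, on the partner port | $r^3$ | $(\kappa r)^{-2}$ |
| any other | remainder | $0$ |

Thus $\mathbb E\chi(q)=O(M(rp+r/\kappa^2))=O(pM^{-2})$.

Adding the four contributions,
$$\Phi/n\ge\Phi^*+\varepsilon\omega p\big(|\mathcal P|/4-O(M^{-2})\big)\ge t_M$$
for $M\ge M_0$. By (1), $C_\lambda\ge t_M$. ∎

## VI. Summary and Discussion

The less-noisy order gives a single-letter capacity region for up to three receivers. With four receivers, the region cannot be approximated by any algorithm. The multi-letter expression (1) approaches it from within, but no computable rule says how many letters are enough for a given accuracy. Likewise, no computable sequence of outer bounds converges to it on every channel of the class.

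The theorem concerns the class as a whole. The alphabets grow with the test and the rate gaps are very small, so particular subclasses may still be solvable.

For two users and a more-noisy eavesdropper, Theorem 2 shows that coding across letters already helps with three ordered outputs. We have not determined whether that secrecy capacity region is computable.

## Appendix A: Proof of Lemma 2

First approximate $F$ by an even polynomial $F_1$ with $F_1(0)=0$ and $F_1''>0$ on $[-2,2]$.

The second derivative of $\psi(tm)$ is $t^2/(1-t^2m^2)$. Letting $t\to0$ and using induction on $l$ shows that every $m^{2l}$ lies in the closed linear span of these functions. So $F_1''$ is uniformly approximated by a rational combination of them, which is positive once the approximation is close enough. Integrating twice from $0$ gives the claim.

The required inequalities are strict and are imposed on a compact interval. A suitable combination can therefore be found by enumeration. ∎

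## Appendix B: Proof of Lemma 3

As functions of $m_f$, the Hessians of $\Psi_{\mathsf B}$ and $\Psi_{\mathsf A}$ are $pr^2(\mathrm{Id}+O(r^2))$ and $(1-r)pr^2(\mathrm{Id}+O(r^2))$. It follows that $\Psi_{\mathsf A}-(1-2r)\Psi_{\mathsf B}$ is convex, and hence so is $\Psi_2-\Psi_3$. The difference $\Psi_3-\Psi_4=\varepsilon\tilde C/\lambda_3$ is convex, and $\Psi_1-\Psi_2$ is convex by (4). The channel is therefore less-noisy.

The same Hessians give $\frac12pr^3\,\mathrm{Id}\preceq\nabla^2\Gamma\preceq2pr^3\,\mathrm{Id}$. From the definitions of the designs,
$$\lambda_3\Psi_3-\Psi_2\le\Gamma(m_f)-\tfrac12r^3|m_N|^2 .$$

Let $\bar m=\mathbb E\bar f$ and $V=\mathbb E|\bar f-\bar m|^2$. Let $\Delta_0$ be the least distance between two distinct values of the vector $\bar f$, which depends only on the test. With an independent copy $\bar f'$,
$$\mathbb E|\bar f-\bar m|\le\mathbb E|\bar f-\bar f'|\le2V/\Delta_0 .$$
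Since $m_f=\bar m+\kappa m_N$,
$$\begin{aligned}\Gamma(m_f)&\le\Gamma(\bar m)+\kappa\nabla\Gamma(\bar m)\cdot m_N+pr^3\kappa^2|m_N|^2\\&\le\mathbb E\big[\Gamma(\bar f)+\kappa\nabla\Gamma(\bar f)\cdot N\big]-pr^3V\Big(\frac14-\frac{4\kappa\sqrt d}{\Delta_0}\Big)+pr^3\kappa^2|m_N|^2 .\end{aligned}$$
For $M\ge M_0$, the last bracket is positive and $p\kappa^2\le1/2$. The claim follows from (2). ∎

## References

[1] M. Benammar and P. Piantanida, "Secrecy capacity region of some classes of wiretap broadcast channels," *IEEE Trans. Inf. Theory*, 2015; arXiv:1407.5572.

[2] T. M. Cover, "Broadcast channels," *IEEE Trans. Inf. Theory*, 1972.

[3] P. Bergmans, "Random coding theorem for broadcast channels with degraded components," *IEEE Trans. Inf. Theory*, 1973.

[4] R. G. Gallager, "Capacity and coding for degraded broadcast channels," *Probl. Peredachi Inf.*, 1974.

[5] J. Körner and K. Marton, "Comparison of two noisy channels," in *Topics in Information Theory*, North-Holland, 1977.

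[6] C. Nair and Z. V. Wang, "The capacity region of the three receiver less noisy broadcast channel," *IEEE Trans. Inf. Theory*, vol. 57, no. 7, pp. 4058–4062, 2011.

[7] A. El Gamal and Y.-H. Kim, *Network Information Theory*. Cambridge Univ. Press, 2011.

[8] E. Ekrem and S. Ulukus, "Secrecy capacity of a class of broadcast channels with an eavesdropper," arXiv:0812.0319.

[9] M. Huang, Y. Liu and Y. Liu, "Sub-optimality of Marton's inner bound for the two-receiver broadcast channel," arXiv:2608.19869.

[10] D. Elkouss and D. Pérez-García, "Memory effects can make the transmission capability of a communication channel uncomputable," arXiv:1601.06101.

[11] C. T. Li, "Undecidability of network coding, conditional information inequalities, and conditional independence implication," *IEEE Trans. Inf. Theory*, 2023.

[12] L. Bowen, M. Chapman, A. Lubotzky and T. Vidick, "The Aldous–Lyons conjecture I: Subgroup tests," arXiv:2408.00110.

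[13] L. Bowen, M. Chapman and T. Vidick, "The Aldous–Lyons conjecture II: Undecidability," arXiv:2501.00173.

[14] Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen, "MIP\*=RE," arXiv:2001.04383.

[15] M. van Dijk, "On a special class of broadcast channels with confidential messages," *IEEE Trans. Inf. Theory*, 1997.

[16] A. Makur and Y. Polyanskiy, "Comparison of channels: Criteria for domination by a symmetric channel," *IEEE Trans. Inf. Theory*, 2018.

[17] C. Méasson, A. Montanari and R. Urbanke, "Maxwell construction: The hidden bridge between iterative and maximum a posteriori decoding," *IEEE Trans. Inf. Theory*, 2008.
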